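\documentclass{siamltex}

\usepackage{amsmath, amssymb}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\init}{\operatorname{in}}

\title{Fr\"oberg's Conjecture for Many Forms in Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Fr\"oberg's conjecture predicts the Hilbert function of $\C[x_1,\dots,x_n]$ modulo $m$ generic forms of degree $d$. For fixed $d$ and large $n$, the general results on it stop short of degree $2d$, where the first Koszul relations occur. We prove the prediction in every degree $D$ up to a constant multiple of $n$, unless $m$ is within a relative distance $O(\sqrt{(D/n)\log(n/D)})$ of an explicit threshold. The proof differentiates syzygies with respect to the coefficients of the forms. This gives linear inequalities among Hilbert functions, to which a maximum principle applies.

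Three applications follow. First, for $m\ge n^{(2d+1)/3+\epsilon}$ and large $n$, the conjecture can fail in at most one degree, and it holds in full for almost all $m$ in each dyadic interval of this range. If only $m/n\to\infty$, it can fail in at most $1+o(D_*)$ degrees, where $D_*$ is the predicted degree of vanishing. Second, we count the forms whose Hessian matrix lies in a generic linear space. Third, we obtain Lefschetz properties and the asymptotic shape of reverse lexicographic initial ideals.
\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{FR\"OBERG'S CONJECTURE FOR MANY FORMS}{FR\"OBERG'S CONJECTURE FOR MANY FORMS}

\section{Introduction}

Generic linear equations are as independent as their number allows. One expects the same of generic equations of higher degree, once the trivial relations $q_iq_j=q_jq_i$ have been discounted. To be precise, let $A$ be the quotient of $\C[x_1,\dots,x_n]$ by $m$ generic forms of degree $d$, and let
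\begin{equation}\label{eq:F}
F(z)=\sum_k F_kz^k=\frac{(1-z^d)^m}{(1-z)^n}.
\end{equation}
Let $D_*$ be the least $k$ with $F_k\le0$, if there is one. Fr\"oberg \cite{Fr} conjectured that $\dim A_k=F_k$ for $k<D_*$, and that $A_k=0$ for $k\ge D_*$. Besides being a basic question of commutative algebra, this is the hypothesis behind the usual estimates for the cost of solving overdetermined systems with Gr\"obner bases \cite{BFS}.

\smallskip

When $m\le n$ the forms are a regular sequence, and the Koszul complex gives a complete answer. The conjecture is also known for $m=n+1$, by a theorem of Stanley \cite{St}, and for $n\le3$, by work of Fr\"oberg and Anick \cite{Fr,An}. Stanley's proof uses powers of linear forms, but these no longer have the predicted series when $m=n+2$ and $n$ is large \cite{BL}.

For arbitrary $m$, progress has been made one degree at a time. Hochster and Laksov \cite{HL} settled degree $d+1$. Aubry \cite{Au} and Nenashev \cite{Ne} treated higher degrees for certain ranges of $m$, and Nenashev deduced the full conjecture for almost all $m$ when $n$ is fixed and $d\to\infty$. Recently Boij, Dannetun, and Lundqvist \cite{BDL} settled degree $d+2$ for $d>2$, and reached degree $2d-1$ for large $n$. In each of these results the products of the generators with the monomials of a given degree are shown either to be independent or to span. Independence is impossible from degree $2d$ onward. Thus for fixed $d$ and large $n$ they give the whole series only when $m$ is at least a constant multiple of $n^d$.

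\medskip

Here we fix $d$ and study the degrees in which Koszul relations of high order are present. For each $D$ we define a number $\xi_D$ as the largest zero of an explicit polynomial, a Hermite polynomial when $d=2$. Our main result, Theorem \ref{thm:main}, is that the conjecture is correct in degree $D$ unless
$$|n-\xi_Dm^{1/d}|=O\Big(\sqrt{nD\log(n/D)}\Big).$$
It applies to all $D$ up to a constant multiple of $n$, and gives the exact value of the Hilbert function.

Consecutive thresholds $\xi_Dm^{1/d}$ near $n$ are at least of order $n/D$ apart, so the excluded windows are disjoint until $D$ is nearly $n^{1/3}$. For quadrics, for instance, it follows that if $m\ge n^{5/3+\epsilon}$ and $n$ is large, then the conjecture can fail in at most one degree. For almost all such $m$, in every dyadic interval, it holds in all degrees, although $D_*$ may be a power of $n$. We do not prove the conjecture in general. The degree whose threshold falls in the window remains undecided, and when $m/n$ is bounded our theorem need not reach the degrees near $D_*$.

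\smallskip

The method compares the effect of removing a form with that of removing a variable. If multiplication by a generic form has a kernel, then differentiating with respect to the form produces socle elements in the quotient. This use of maximal rank goes back to Flanders \cite{Fl}, and the idea of following the kernel as forms are added one at a time appears in \cite{Ne}. To count the socle elements we must know how much a subspace grows when multiplied by forms, and we test this with large generic matrices, as is done in the theory of noncommutative rank \cite{FR}. The test is another problem of the same kind in a lower degree, so an induction is possible. It shows that the error in the predicted Hilbert function decays exponentially with the distance from the threshold. Being an integer, the error is then zero.

\medskip

In \S\ref{sec:thresholds} we fix notation and study the thresholds. In \S\ref{sec:modules} we construct the modules needed for the induction and prove inequalities among their Hilbert functions. The main theorem is deduced in \S\ref{sec:max}. We apply it to the whole Hilbert series in \S\ref{sec:froberg}, to Hessians in \S\ref{sec:hessian}, and to Lefschetz properties and initial ideals in \S\ref{sec:initial}.

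\section{Generic forms, model series, and thresholds}\label{sec:thresholds}

Throughout, $d\ge2$ is fixed, and all constants, implied or not, depend only on $d$. Let $S=\C[x_1,\dots,x_n]$. A collection of forms is \emph{generic} if all of its coefficients are algebraically independent over $\Q$. A matrix whose entries are rational polynomials in these coefficients then has the largest rank among all its specializations. We write $A(n,m)$ for the quotient of $S$ by $m$ generic forms of degree $d$. Coefficients and graded pieces of negative index are zero.

\smallskip

To locate the first sign change of series such as \eqref{eq:F}, we use simpler ones. A \emph{model series} is one of the form
$$\Phi=\sum_k\phi_k(\nu)z^k=\exp\Big(\nu z-\sum_{i\ge1}c_iz^i\Big),\qquad c_i\ge0,$$
where $\nu$ is a real variable. Multiplying by a polynomial $1-\sum_{i\ge1}\lambda_iz^i$ with all $\lambda_i\ge0$ gives another model series. One has
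\begin{gather}
\phi_k(\nu+s)=\sum_{i=0}^k\phi_{k-i}(\nu)\frac{s^i}{i!},\label{eq:taylor}\\
k\phi_k=\nu\phi_{k-1}-\sum_{i=1}^k ic_i\phi_{k-i}.\label{eq:rec}
\end{gather}
For $k\ge1$, define the \emph{threshold}
$$\tau_k=\tau_k(\Phi)=\min\{\nu:\phi_1(\nu),\dots,\phi_k(\nu)\ge0\}.$$
It is non-negative, and non-decreasing in $k$. It is also non-decreasing in each $c_i$, since $\exp(sz^i)$ has non-negative coefficients for $s\ge0$. By \eqref{eq:taylor}, $\phi_0,\dots,\phi_k$ are positive for $\nu>\tau_k$. Hence $\tau_k$ is the only possible value of $\nu$ at which $\phi_1,\dots,\phi_{k-1}\ge0$ and $\phi_k=0$.

\smallskip

\begin{lemma}\label{lem:model}
Let $\Phi$ be a model series.
\begin{romannum}
\item If $\phi_0,\dots,\phi_k>0$ at $\nu$, then the ratios $\rho_j=\phi_j/\phi_{j-1}$ satisfy $\nu\ge\rho_1\ge2\rho_2\ge\dots\ge k\rho_k$.
\item Suppose $k=1$, or $c_i>0$ for some $2\le i\le k$. At $\nu=\tau_k$ we have $\phi_0,\dots,\phi_{k-1}>0$ and $\phi_k=0$. Moreover $\tau_k$ is a smooth function of $c_1,\dots,c_k$, with
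\begin{equation}\label{eq:euler}
\frac{\partial\tau_k}{\partial c_i}=\frac{\phi_{k-i}}{\phi_{k-1}},\qquad \sum_i ic_i\frac{\partial\tau_k}{\partial c_i}=\tau_k.
\end{equation}
\item Under the hypothesis of {\rm (ii)}, if $T>0$ and $\tau_k\le T$, then $\sum_{i\le k}c_i(k/3T)^i\le k/3$.
\end{romannum}
\end{lemma}

\begin{proof}
By \eqref{eq:rec},
$$j\rho_j=\nu-c_1-\sum_{i=2}^j\frac{ic_i}{\rho_{j-1}\cdots\rho_{j-i+1}}.$$
If $\rho_1\ge\dots\ge\rho_j$, then replacing $j$ by $j+1$ does not decrease the sum. This proves (i) by induction.

For (ii), take $\nu=\tau_k$, and let $j\le k$ be least with $\phi_j=0$. Suppose $j<k$. Since $\phi_{j+1}\ge0$, equation \eqref{eq:rec} forces $c_2=\dots=c_{j+1}=0$. Then $\phi_j=(\nu-c_1)^j/j!$, so $\nu=c_1$. But now the least $i\ge2$ with $c_i>0$ has $\phi_i=-c_i<0$, a contradiction. Thus $j=k$. As $\phi_k'=\phi_{k-1}>0$, the zero is simple, and \eqref{eq:euler} follows from implicit differentiation and \eqref{eq:rec}.

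Finally, (i) and the inequality $(k-1)!\ge(k/3)^{k-1}$ give, for $1\le i\le k$,
$$\frac{\phi_{k-i}}{\phi_{k-1}}\ge\frac{(k-1)\cdots(k-i+1)}{T^{i-1}}\ge\Big(\frac k{3T}\Big)^{i-1}.$$
Substituting in \eqref{eq:euler} yields (iii).
\end{proof}

\smallskip

The next lemma shows how to lower the degree by one while keeping the threshold fixed.

\begin{lemma}\label{lem:test}
Let $k\ge2$ and $\Phi=f\Gamma$, where $\Gamma=\sum\gamma_lz^l$ is a model series with $c_2>0$, and $f=1-\sum_{i\ge1}\lambda_iz^i$ is a polynomial with all $\lambda_i\ge0$. Let $1\le j\le k$, and assume $\lambda_1>0$ if $j=1$. Evaluating at $\nu=\tau_k(\Phi)$, set
$$\mu=\phi_{k-1}/\gamma_{k-j},\qquad \tilde f=f-\mu z^{j-1}.$$
Then $\tilde f(0)>0$ and $\tau_{k-1}(\tilde f\Gamma/\tilde f(0))=\tau_k(\Phi)$.

If $f=1$, $j=d$, and $\mu\ge1$, then also $\tau_{k-1}((1-\mu z^d)\Phi)\le\tau_k(\Phi)$.
\end{lemma}

\begin{proof}
Since $1/f$ has non-negative coefficients, $\gamma_0,\dots,\gamma_{k-1}>0$. By Lemma \ref{lem:model}(i), each ratio $\gamma_{l-i}/\gamma_l$ is non-decreasing in $l$ for $0\le l\le k-1$. Thus the coefficient of $z^l$ in $\tilde f\Gamma$, divided by $\gamma_l$, is non-increasing in $l$. It vanishes for $l=k-1$ by the choice of $\mu$, so the earlier coefficients are non-negative. When $j=1$, this vanishing also gives $\tilde f(0)\gamma_{k-1}\ge\lambda_1\gamma_{k-2}>0$. The first claim follows.

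In the second case $\mu=\rho_{k-1}\cdots\rho_{k-d+1}\ge1$, so $\rho_l\ge1$ for $l\le k-d+1$. Therefore $\phi_l-\mu\phi_{l-d}\ge\phi_l-\mu\phi_{l-d+1}\ge0$ for $l\le k-1$.
\end{proof}

\medskip

For $D\ge d$, let $\xi_D$ be the threshold $\tau_D$ of $\exp(\nu z-z^d)$. Equivalently, $\xi_D$ is the largest real zero of
$$\sum_{0\le j\le D/d}\frac{(-1)^j\nu^{D-dj}}{j!\,(D-dj)!}.$$
Rescaling $z$ shows that $\exp(\nu z-mz^d)$ has threshold $\xi_Dm^{1/d}$. When $d=2$, $\xi_D$ is twice the largest zero of the Hermite polynomial $H_D$, so $\xi_D\sim\sqrt{8D}$ \cite[\S6.32]{Sz}.

\begin{lemma}\label{lem:xi}
Let $b_k=d(k-1)\cdots(k-d+1)$. A number $\nu>0$ exceeds $\xi_D$ if, and only if, there are positive $y_1,\dots,y_D$ with $y_k\le1$ for $k<d$ and
\begin{equation}\label{eq:y}
y_k\le1-\frac{b_k\nu^{-d}}{y_{k-1}\cdots y_{k-d+1}},\qquad d\le k\le D.
\end{equation}
Consequently $\xi_D^d\asymp D^{d-1}$, and $\xi_{D+1}^d\ge(1+1/D)\xi_D^d$.
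\end{lemma}

\begin{proof}
By \eqref{eq:rec}, the numbers $k\phi_k/(\nu\phi_{k-1})$ satisfy these conditions with equality for as long as they are positive. By induction they are at least as large as any other positive solution. This proves the criterion.

A solution requires $b_D\nu^{-d}<1$, while the constant $y_k=(d-1)/d$ is a solution if $b_D\nu^{-d}\le(d-1)^{d-1}/d^d$. Thus $\xi_D^d\asymp D^{d-1}$.

If $y_1,\dots,y_{D+1}$ is a solution for $\nu$, then $y_2,\dots,y_{D+1}$ is one for $\nu(1+1/D)^{-1/d}$, because $b_{k+1}\ge(1+1/D)b_k$ for $k\le D$. This gives the last claim.
\end{proof}

\smallskip

\noindent
\textit{Remark.} The recursion \eqref{eq:y}, and the constant $(d-1)^{d-1}/d^d$, are of the kind met in Shearer's analysis of the Lov\'asz local lemma \cite{Sh}.

\section{Construction of auxiliary modules, and their Hilbert functions}\label{sec:modules}

A \emph{block} with $p$ rows, and $r_j$ columns of degree $j$, is the cokernel of a generic homogeneous map
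$$\bigoplus_{j=0}^dS(-j)^{r_j}\longrightarrow S^p.$$
We consider the modules
\begin{equation}\label{eq:M}
M=A(n,m)\otimes_SB_1\otimes_S\dots\otimes_SB_t,
\end{equation}
where $B_i$ is a block with $p_i$ rows and $r_{ij}$ columns of degree $j$, and all the forms involved are jointly generic. Only the proportions $r_{ij}/p_i$ will matter. Accordingly, a \emph{datum} is a tuple
$$X=(n,m,f_1,\dots,f_t),\qquad f_i=1-\sum_{j=0}^d\lambda_{ij}z^j,$$
with integers $n,m,t\ge0$, real $\lambda_{ij}\ge0$, and $\lambda_{i0}\le1$. It is \emph{normalized} if all $\lambda_{i0}=0$.

\begin{lemma}\label{lem:limit}
As all $p_i\to\infty$ with $r_{ij}/p_i\to\lambda_{ij}$, the ratio $\dim M_k/(p_1\cdots p_t)$ tends to a limit $h_k(X)$, which is Lipschitz in the $\lambda_{ij}$.
\end{lemma}

\begin{proof}
Call the ratio $H(p,r)$, and let $s=\max_{l\le k}\dim S_l$. Adding a column to $B_i$ changes $H$ by at most $s/p_i$. A block with $p_i'$ rows and $\lfloor p_i'/p_i\rfloor r_{ij}$ columns of degree $j$ specializes to the direct sum of $\lfloor p_i'/p_i\rfloor$ copies of $B_i$ and a free module of rank less than $p_i$. Hence the upper limit in question is at most
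$$H(p,r)+s\sum_{i,j}|r_{ij}/p_i-\lambda_{ij}|$$
for every fixed $(p,r)$, and so is at most the lower limit. The Lipschitz bound passes to the limit.
\end{proof}

\smallskip

If $t=0$, then $h_k(X)=\dim A(n,m)_k$. In general, define the expected values $F_k(X)$ and the \emph{excess} $E_k(X)$ by
$$\sum_kF_k(X)z^k=\frac{(1-z^d)^m}{(1-z)^n}f_1\cdots f_t,\qquad E_k(X)=h_k(X)-F_k(X).$$
A column of degree $0$ simply eliminates a row. Thus $h_0(X)=F_0(X)=\prod f_i(0)$. Moreover, if $f_i(0)>0$, then replacing $f_i$ by $f_i/f_i(0)$ divides both $h_k$ and $F_k$ by $f_i(0)$.

\smallskip

We use genericity through the following standard fact (compare \cite{Fl}).

\begin{lemma}\label{lem:tangent}
Let $T(u)$ be a matrix depending polynomially on a complex vector $u$, and suppose its rank is maximal at $u_0$. Then every directional derivative of $T$ at $u_0$ maps the kernel of $T(u_0)$ into the image of $T(u_0)$.
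\end{lemma}

\begin{proof}
The rank is constant near $u_0$, so a vector in the kernel extends to a holomorphic $b(u)$ with $T(u)b(u)=0$. Differentiate this identity.
\end{proof}

\smallskip

For a datum with $n\ge1$, let $X^-$ be obtained by replacing $n$ by $n-1$.

\begin{proposition}\label{prop:ineq}
Let $X$ be normalized, with $n\ge1$. Let $k\ge1$ and $\mu>0$.
\begin{romannum}
\item Suppose $m\ge1$. Let $X'$ be obtained from $X$ by replacing $m$ by $m-1$, and let $Y$ and $Y'$ be obtained from $X$ by appending the polynomials $1-\mu z^{d-1}$ and $1-\mu z^d$, respectively. Then
\begin{align}
h_k(X)-h_k(X^-)&\le\mu\big(h_k(X')-h_k(X)\big)+h_{k-1}(Y),\label{eq:form1}\\
h_k(X)-h_k(X^-)&\le(\mu-1)\big(h_k(X')-h_k(X)\big)\label{eq:form2}\\
&\qquad+h_{k-1}(Y)+\sum_{a\ge1}h_{k-ad}(Y').\notag
\end{align}
\item Suppose $\lambda_{ij}>0$, and that $\mu\le1$ if $j=1$. Let $X_\delta$ and $Y$ be obtained from $X$ by replacing $f_i$ by $f_i+\delta z^j$ and $f_i-\mu z^{j-1}$, respectively. Then, as $\delta\to0^+$,
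\begin{equation}\label{eq:col}
h_k(X)-h_k(X^-)\le\mu\,\frac{h_k(X_\delta)-h_k(X)}\delta+h_{k-1}(Y)+o(1).
\end{equation}
\end{romannum}
Inequalities \eqref{eq:form2} and \eqref{eq:col} also hold with $E$ in place of $h$.
\end{proposition}

\begin{proof}
Take $M$ as in \eqref{eq:M}, with all $p_i=p$ and $r_{ij}=\lfloor\lambda_{ij}p\rfloor$, and let $r=\lfloor\mu p\rfloor$. Let $Z\subseteq M_{k-1}$ be the subspace annihilated by $S_1$. The module $M/x_nM$ is the corresponding one in $n-1$ variables, and
\begin{equation}\label{eq:Z}
\dim M_k-\dim(M/x_nM)_k=\dim x_nM_{k-1}\le\codim Z.
\end{equation}

For (i), write $M=M'/qM'$, where $q$ is the last of the $m$ forms. For $a\ge0$, let $K_a$ be the kernel of the surjection
$$M_{k-ad}\longrightarrow(q^aM'/q^{a+1}M')_k$$
given by multiplication by $q^a$, and let $e_a=\codim K_a$. Then $K_0=0$, and
\begin{equation}\label{eq:sum}
\sum_{a\ge1}e_a=\dim M'_k-\dim M_k.
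\end{equation}

We claim that $S_dK_{a+1}\subseteq K_a$. An element of $K_{a+1}$ has a representative $b\in M'$ with $q^{a+1}b=q^{a+2}b'$ for some $b'$. Replacing $b$ by $b-qb'$, we may assume $q^{a+1}b=0$. Apply Lemma \ref{lem:tangent} to the map $q^{a+1}:M'_{k-(a+1)d}\to M'_k$, as a function of $q\in S_d$. It gives $(a+1)q^avb\in q^{a+1}M'$ for every $v\in S_d$, which is the claim. In particular $S_{d-1}K_1\subseteq Z$.

Now suppose subspaces $K\subseteq M_l$ and $K'\subseteq M_{l+j}$ satisfy $S_jK\subseteq K'$. Let $B^{(j)}$ be a new block, with $p$ rows and $r$ columns, all of degree $j$. Its matrix induces a map $(M_l/K)^r\to(M_{l+j}/K')^p$, whose cokernel is a quotient of $(M\otimes B^{(j)})_{l+j}$. Therefore
$$p\codim K'\le r\codim K+\dim(M\otimes B^{(j)})_{l+j}.$$
Applied to the inclusions just found, this gives
\begin{align}
\codim Z&\le\frac rp\,e_1+\frac1p\dim(M\otimes B^{(d-1)})_{k-1},\label{eq:e1}\\
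e_a&\le\frac rp\,e_{a+1}+\frac1p\dim(M\otimes B^{(d)})_{k-ad}.\label{eq:ea}
\end{align}
Combine \eqref{eq:Z} and \eqref{eq:e1}, and bound $e_1$ by the sum \eqref{eq:sum}. Dividing by $p^t$ and letting $p\to\infty$ yields \eqref{eq:form1}. To obtain \eqref{eq:form2}, use instead the bound
$$\frac rp\,e_1\le\Big(\frac rp-1\Big)\sum_{a\ge1}e_a+\frac1p\sum_{a\ge1}\dim(M\otimes B^{(d)})_{k-ad},$$
which results from summing \eqref{eq:ea} over $a\ge1$.

\smallskip

For (ii), write $M=P\otimes B_i$, and let $M'$ be obtained by omitting from $B_i$ one column $v\in S_j^p$. Then $M_k$ is the cokernel of the map $P_{k-j}\to M'_k$, $b\mapsto b\otimes v$. The kernel $K$ of this map thus has codimension $\dim M'_k-\dim M_k$. By Lemma \ref{lem:tangent}, $K\otimes S_j^p$ maps to zero in $M_k$, so $K\otimes S_{j-1}^p$ maps into $Z$.

Let $M''$ be obtained from $M$ by adding to $B_i$ another $r$ columns of degree $j-1$. The image of $P_{k-j}$ in $M_{k-1}/Z$ under each of these has dimension at most $\codim K$. Hence, by \eqref{eq:Z},
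$$\dim M_k-\dim(M/x_nM)_k\le r(\dim M'_k-\dim M_k)+\dim M''_{k-1}.$$
This is valid for every positive value of $r_{ij}$. Average it over the $\lfloor\delta p\rfloor$ largest values not exceeding $\lambda_{ij}p$, so that the first term on the right telescopes. Dividing by $p^t$, letting $p\to\infty$, and using the Lipschitz bound of Lemma \ref{lem:limit} on the other terms gives \eqref{eq:col}.

\smallskip

For the last statement it suffices to see that \eqref{eq:form2} and \eqref{eq:col} are equalities for the expected values. Writing $F_l=F_l(X)$, both left sides become $F_{k-1}$. The right side of \eqref{eq:form2} becomes
$$(\mu-1)\sum_{a\ge1}F_{k-ad}+(F_{k-1}-\mu F_{k-d})+\sum_{a\ge1}(F_{k-ad}-\mu F_{k-(a+1)d})=F_{k-1}.$$
With $G=F/f_i$, that of \eqref{eq:col} becomes $\mu G_{k-j}+(F_{k-1}-\mu G_{k-j})=F_{k-1}$.
\end{proof}

\section{A maximum principle, and the Hilbert function in a given degree}\label{sec:max}

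In this section $N$ is the number of variables of interest, while $n\le N$ varies. Fix $D\ge d$ with $D/N$ small enough that $\log(N/D)\ge1$ and
$$\eta=\sqrt{(D/N)\log(N/D)}\le1/2.$$
Note that $D/N\le\eta^2$ and $\eta N\ge1$. Set
$$\kappa=\eta/10,\qquad\Lambda=100/\eta^2,\qquad W=2(15N/D)^D,$$
so that
\begin{equation}\label{eq:W}
\log(W\Lambda^D)\le10D\log(N/D)=100\kappa\eta N.
\end{equation}

Given real numbers $\sigma>0$ and $m_0\ge3N$, we attach to a normalized datum $X$ the model series
$$\Phi_X=\exp\big(\nu z-\sigma z^2-(m+m_0)z^d\big)f_1\cdots f_t,$$
and write $\tau_k(X)=\tau_k(\Phi_X)$. This does not depend on $n$. The term in $\sigma$ ensures that Lemmas \ref{lem:model} and \ref{lem:test} always apply, and the term in $m_0$ ensures that a single form has little effect on the threshold. Let $\tau_*$ be the value of $\tau_D(X)$ when $m=t=0$.

For $1\le k\le D$, let $\mathcal X_k$ be the set of normalized data with $n\le N$ and $\tau_k(X)\le3N-k$.

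\begin{lemma}\label{lem:W}
If $X\in\mathcal X_k$, then $h_k(X)\le W$ and $E_k(X)\le W$.
\end{lemma}

\begin{proof}
Let the $c_i$ be those of $\Phi_X$. Both $h_k(X)$ and $|F_k(X)|$ are at most the coefficient of $z^k$ in $(1-z)^{-N}\exp(\sum_{i\le k}c_iz^i)$. Evaluating this series at $z=k/9N$ and using Lemma \ref{lem:model}(iii) bounds the coefficient by
$$(9N/k)^ke^{k/8}e^{k/3}\le(15N/k)^k\le W/2.$$
Both claims follow.
\end{proof}

\smallskip

\begin{proposition}\label{prop:decay}
Let $1\le k\le D$ and $X\in\mathcal X_k$.
\begin{romannum}
\item If $m_0=15N/\eta$, then
$$E_k(X)\le U_k(X):=W\Lambda^k\exp\big(\kappa\,[(1+\eta)\tau_k(X)-n]\big).$$
\item If $m_0=3N$, then
$$h_k(X)\le V_k(X):=W\Lambda^k\exp\big(\kappa\,[n+\tau_*-(1-\eta)\tau_k(X)]\big).$$
\end{romannum}
\end{proposition}

\begin{proof}
We use induction on $k$, for all $t$ at once. Forms and columns of degree greater than $k$ affect none of $h_k$, $F_k$, $\tau_k$, so it is enough to consider data without them. For fixed $t$, such data in $\mathcal X_k$ form a compact set, by Lemma \ref{lem:model}. Let $R$ be the maximum on this set of $E_k/U_k$ in case (i), and of $h_k/V_k$ in case (ii). Suppose $R>1$, and let it be attained at $X$.

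We have $n\ge1$, since for $n=0$ we would have $U_k(X)\ge W$ and $h_k(X)=0$. Also $m\ge1$ or some $\lambda_{ij}>0$, since otherwise $E_k(X)=0$ and $V_k(X)\ge W$. The data $X^-$, $X'$, $X_\delta$ of Proposition \ref{prop:ineq} lie in the same compact set whenever they are defined, so the ratio is at most $R$ at each of them.

\smallskip

Suppose first that some $\lambda_{ij}>0$. Apply Lemma \ref{lem:test} with $f=f_i$ and $\Gamma=\Phi_X/f_i$ to define $\mu$, taking $\mu=1$ if $k=1$. Implicit differentiation of $\phi_k=0$ gives
$$\frac{\partial\tau_k}{\partial\lambda_{ij}}=\frac{\gamma_{k-j}}{\phi_{k-1}}=\frac1\mu.$$
Let $Y$ be as in Proposition \ref{prop:ineq}(ii). If $k=1$, then $h_0(Y)=E_0(Y)=0$. If $k\ge2$, the normalization of $Y$ has $\tau_{k-1}$ equal to $\tau_k(X)$, and so lies in $\mathcal X_{k-1}$. Since $0<\tilde f(0)\le1$, induction gives $E_{k-1}(Y)\le U_k(X)/\Lambda$ in case (i), and $h_{k-1}(Y)\le V_k(X)/\Lambda$ in case (ii).

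Now use \eqref{eq:col}, for $E$ or for $h$. Dividing by $RU_k(X)$ or $RV_k(X)$, and letting $\delta\to0$, we obtain respectively
$$1-e^{\kappa}\le-\kappa(1+\eta)+\frac1\Lambda,\qquad 1-e^{-\kappa}\le\kappa(1-\eta)+\frac1\Lambda.$$
Since $|e^{\pm\kappa}-1\mp\kappa|\le\kappa^2$, either implies $\kappa\eta\le\kappa^2+1/\Lambda$. This reads $\eta^2/10\le\eta^2/50$, which is false.

\smallskip

Suppose next that $m\ge1$, so $k\ge d$. Define $\mu$ by $1/\mu=\tau_k(X)-\tau_k(X')$. The series $\Phi_X$ makes sense for real $m$. By the mean value theorem and \eqref{eq:euler}, there is an $\tilde m\in(m-1,m)$ for which $1/\mu=\phi_{k-d}/\phi_{k-1}$ at the threshold. Also by \eqref{eq:euler}, any threshold $\tau$ occurring here satisfies
\begin{equation}\label{eq:slope}
0\le\frac{\partial\tau}{\partial m}\le\frac\tau{dm_0}.
\end{equation}
Hence $\mu\ge10/\eta$ in case (i), and $\mu\ge2$ in case (ii).

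Let $Y$ and $Y'$ be as in Proposition \ref{prop:ineq}(i). Apply Lemma \ref{lem:test} at $\tilde m$, with $f=1$ and $j=d$. By \eqref{eq:slope}, passing from $\tilde m$ to $m$ increases a threshold that is at most $3N$ by less than $1$. Therefore
$$|\tau_{k-1}(Y)-\tau_k(X)|\le1,\qquad\tau_l(Y')\le\tau_k(X)+1\quad(1\le l<k).$$
In particular $Y\in\mathcal X_{k-1}$ and $Y'\in\mathcal X_l$, so induction applies to them.

In case (i), since $E_l=0$ for $l\le0$, this gives
$$E_{k-1}(Y)+\sum_{a\ge1}E_{k-ad}(Y')\le e^{2\kappa}U_k(X)\sum_{l\ge1}\Lambda^{-l}\le\frac2\Lambda U_k(X).$$
Dividing \eqref{eq:form2}, for $E$, by $RU_k(X)$, and writing $x=\kappa(1+\eta)/\mu$, we find
$$1-e^\kappa\le-(\mu-1)(1-e^{-x})+\frac2\Lambda.$$
Both $x$ and $1/\mu$ are at most $\eta/10$, so
$$(\mu-1)(1-e^{-x})\ge\kappa(1+\eta)(1-1/\mu)(1-x)\ge\kappa(1+\eta/2).$$
Thus $\kappa\eta/2\le\kappa^2+2/\Lambda$, that is, $\eta^2/20\le3\eta^2/100$, which is false.

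In case (ii), dividing \eqref{eq:form1} by $RV_k(X)$ gives
$$1-e^{-\kappa}\le\mu\big(e^{\kappa(1-\eta)/\mu}-1\big)+\frac2\Lambda\le\kappa(1-\eta)+\kappa^2+\frac2\Lambda.$$
Thus $\kappa\eta\le2\kappa^2+2/\Lambda$, that is, $\eta^2/10\le\eta^2/25$, which is again false. Hence $R\le1$.
\end{proof}

\medskip

We can now return to the ring $A(N,m)$ itself.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$, depending only on $d$, with the following property. Let $m\ge1$, $d\le D\le cN$, and $\eta=\sqrt{(D/N)\log(N/D)}$. Let $F_k$ be the coefficient of $z^k$ in $(1-z^d)^m/(1-z)^N$.
\begin{romannum}
\item If $\xi_Dm^{1/d}\le(1-C\eta)N$, then $\dim A(N,m)_k=F_k>0$ for $0\le k\le D$. Moreover, multiplication by $x_N$ from degree $k-1$ to degree $k$ is injective for $k\le D$.
\item If $\xi_Dm^{1/d}\ge(1+C\eta)N$, then $A(N,m)_D=0$, and $F_k\le0$ for some $k\le D$.
\end{romannum}
Thus Fr\"oberg's conjecture holds in all degrees up to $D$ in the first case, and in all degrees from $D$ onward in the second.
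\end{theorem}

\begin{proof}
We choose $C$ large, and then $c$ so small that $C\eta\le1/4$ and the assumptions of this section hold. Implied constants below do not depend on $C$. By continuity, $\sigma$ may be taken so small that
$$\tau_D(X)\le\xi_D(m+m_0)^{1/d}+1,\qquad\tau_*\le\xi_Dm_0^{1/d}+1,$$
where $X=(N,m)$ is the datum with $t=0$.

\smallskip

For (i), take $m_0=15N/\eta$. By Lemma \ref{lem:xi},
$$\xi_D^dm_0=O(D^{d-1}N/\eta)=O(\eta N^d).$$
Since $\xi_D^dm\le(1-C\eta)N^d$, it follows that $\tau_D(X)\le(1-C\eta/d+O(\eta))N$. For large $C$, then,
$$N-1-(1+\eta)\tau_D(X)>100\eta N.$$
Proposition \ref{prop:decay}(i), the monotonicity of thresholds, and \eqref{eq:W} now give $E_k(n,m')<1$ for $n\in\{N-1,N\}$, $m'\le m$, and $k\le D$. This excess is an integer, so
$$\dim A(n,m')_k\le F_k(n,m').$$
Equality follows by induction on $m'$. Indeed, it holds for $m'=0$, and if it holds for $m'-1$ in all degrees up to $D$, then
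$$\dim A(n,m')_k\ge\dim A(n,m'-1)_k-\dim A(n,m'-1)_{k-d}=F_k(n,m').$$
Finally, multiplication by $x_N$ into degree $k$ has rank $F_k(N,m)-F_k(N-1,m)=F_{k-1}(N,m)$. It is therefore injective, and so $F_k\ge F_0=1$.

\smallskip

For (ii), take $m_0=3N$, so that
$$\xi_Dm_0^{1/d}=O\big(N(D/N)^{1-1/d}\big)=O(\eta N).$$
To show $A(N,m)_D=0$ we may assume $m$ is the least integer satisfying the hypothesis. Since $\xi_D<N$ for small $c$, we have $m\ge2$, and so $\xi_Dm^{1/d}\le2N$. Hence $X\in\mathcal X_D$ when $c$ is small. For large $C$,
$$(1-\eta)\tau_D(X)-N-\tau_*\ge(1-\eta)(1+C\eta)N-N-O(\eta N)>100\eta N.$$
By Proposition \ref{prop:decay}(ii) and \eqref{eq:W}, $\dim A(N,m)_D<1$.

It remains to show that $F_0,\dots,F_D$ cannot all be positive. Suppose they are. Let $s=\lceil\eta N\rceil$, and
$$G=\frac{e^{-mz^d}}{(1-z)^{N+s}}=F(z)\exp\Big(m\sum_{i\ge2}\frac{z^{di}}i\Big)(1-z)^{-s}.$$
Then $G_0,\dots,G_D>0$. Up to degree $D$, consecutive coefficients of $(1-z)^{-s}$ grow by a factor of at least $s/D\ge1/\eta$, so $G_{k-1}\le\eta G_k$ for $k\le D$. Logarithmic differentiation now gives, for $1\le k\le D$,
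\begin{align*}
kG_k&=(N+s+k-1)G_{k-1}-dm(G_{k-d}-G_{k-d-1})\\
&\le\nu_1G_{k-1}-d(1-\eta)mG_{k-d},
\end{align*}
where $\nu_1=(1+3\eta)N$. The numbers $y_k=kG_k/(\nu_1G_{k-1})$ thus satisfy the conditions of Lemma \ref{lem:xi} with $\nu^d=\nu_1^d/((1-\eta)m)$. Therefore
$$(1+3\eta)N>(1-\eta)\xi_Dm^{1/d}\ge(1-\eta)(1+C\eta)N,$$
which is false for $C\ge8$.
\end{proof}

\section{Application to Fr\"oberg's conjecture}\label{sec:froberg}

We again write $n$ for the number of variables, and $A=A(n,m)$. Call a degree \emph{exceptional} if the Hilbert function of $A$ differs there from Fr\"oberg's prediction. If $m\ge\dim S_d$ there is no such degree, so we assume $m\le n^d$. Let
$$L=\Big(\frac{n^d}m\Big)^{1/(d-1)},\qquad\omega(n,m)=\sqrt{\frac{L^3}n\log\frac nL}.$$

\begin{theorem}\label{thm:series}
There is a constant $C'$ such that the following hold for $C'n\le m\le n^d$.
\begin{romannum}
\item $D_*\asymp L$. The exceptional degrees lie in a set of at most $1+O(\omega(n,m))$ consecutive integers, and the least degree in which $A$ vanishes differs from $D_*$ by at most this number.
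\item Fr\"oberg's conjecture holds in all degrees for $A(n,m')$, for all but $O(\omega(n,m)\,m)$ of the integers $m'\in[m,2m]$.
\end{romannum}
\end{theorem}

\begin{proof}
Let $T_D=\xi_Dm^{1/d}$. By Lemma \ref{lem:xi}, $(T_D/n)^d\asymp(D/L)^{d-1}$. As $L\ge1$, we can choose $D_1\ge d$ with $D_1\asymp L$ and $T_{D_1}\ge2n$. Since $L/n=(n/m)^{1/(d-1)}$, taking $C'$ large ensures that $D_1\le\min(c,1/3)n$ and
$$\theta:=C\sqrt{(D_1/n)\log(n/D_1)}\le1/2.$$
Theorem \ref{thm:main} then applies to every $D\in[d,D_1]$ outside
$$J=\{D: d\le D\le D_1,\ |T_D/n-1|<\theta\}.$$
By Lemma \ref{lem:xi}, $T_{D+1}/T_D\ge(1+1/D_1)^{1/d}$ in this range. Thus $J$ consists of consecutive integers, and
$$|J|\le1+O(\theta D_1)=1+O(\omega(n,m)).$$
Let $D_0\asymp L$ be the least $D\ge d$ with $T_D>(1-\theta)n$. In degrees below $D_0$ we have $\dim A_k=F_k>0$. In degrees at least $D_0+|J|$, both $A$ and the predicted Hilbert function vanish. This proves (i).

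The same $D_1$ and $\theta$ serve for every $m'\in[m,2m]$. The corresponding set $J$ is empty unless $|\xi_D(m')^{1/d}/n-1|<\theta$ for some $D\le D_1$. Each $D$ accounts for $O(1+\theta m)=O(\theta m)$ values of $m'$, which proves (ii).
\end{proof}

\smallskip

\begin{corollary}\label{cor:series}
Fix $d\ge2$ and $\epsilon>0$, and let $n\to\infty$.
\begin{romannum}
\item For every $m\ge n^{(2d+1)/3+\epsilon}$ there is at most one exceptional degree, once $n$ is large.
\item Uniformly for such $m$, Fr\"oberg's conjecture holds in full for all but $o(m)$ of the numbers of forms between $m$ and $2m$.
\item If $m/n\to\infty$, there are at most $1+o(D_*)$ exceptional degrees.
\end{romannum}
\end{corollary}

\begin{proof}
In (i) and (ii) we have $L\le n^{1/3-\epsilon/(d-1)}$, so $\omega\to0$. In (iii) we have $L/n\to0$, so $\omega/L\to0$.
\end{proof}

\smallskip

For example, for almost all $m$ between $n^{7/4}$ and $2n^{7/4}$, the quotient by $m$ generic quadrics has exactly the predicted series. Its top degree is asymptotic to $n^2/8m$, and so is of order $n^{1/4}$.

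\section{Application to Hessians}\label{sec:hessian}

For $d=2$ the results above answer a question about second derivatives. Let $\mathcal U$ be the space of symmetric $n\times n$ matrices cut out by $m$ generic linear equations. Let $\mathcal U_k$ be the space of forms of degree $k$ whose Hessian matrix lies in $\mathcal U$ at every point. Equivalently, $\mathcal U_k$ consists of the symmetric tensors of order $k$ all of whose matrix slices lie in $\mathcal U$.

\begin{corollary}
Let $C'n\le m\le n^2$. For all $k$ outside a set of $1+O(\omega(n,m))$ consecutive integers,
$$\dim\mathcal U_k=\sum_{0\le j\le k/2}(-1)^j\binom mj\binom{n+k-2j-1}{n-1}$$
if $k<D_*$, and $\mathcal U_k=0$ if $k\ge D_*$. For the numbers of equations covered by Corollary \ref{cor:series}{\rm (ii)}, this holds for all $k$.
\end{corollary}

\begin{proof}
Each equation of $\mathcal U$, applied to the Hessian of a form $G$, reads $q_i(\partial)G=0$ for a quadric $q_i$, and these quadrics are generic. Under the differentiation pairing, $\mathcal U_k$ is thus the annihilator of $(q_1,\dots,q_m)_k$, and has dimension $\dim A(n,m)_k$. The displayed sum is $F_k$.
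\end{proof}

\section{Application to Lefschetz properties and initial ideals}\label{sec:initial}

Recall that a graded Artinian algebra is \emph{level} if its socle lies in a single degree. It has the \emph{strong Lefschetz property} if, for some linear form, multiplication by each of its powers has maximal rank in every degree.

\begin{corollary}
For all but $o(m)$ of the integers $m'\in[m,2m]$ in Corollary \ref{cor:series}{\rm (ii)}, the algebra $A(n,m')$ is level and has the strong Lefschetz property.
\end{corollary}

\begin{proof}
This is clear if $m'\ge\dim S_d$. Otherwise, suppose the set $J$ in the proof of Theorem \ref{thm:series} is empty. Then the algebra vanishes in degree $D_0$, while by Theorem \ref{thm:main}(i) multiplication by $x_n$ is injective into each lower degree. Both properties follow.
\end{proof}

\smallskip

Finally, let $I\subset S$ be generated by $m$ generic forms of degree $d$, with $n$ arbitrary. Let $\init(I)$ be its initial ideal in the graded reverse lexicographic order with $x_1>\dots>x_n$. Moreno-Soc\'ias \cite{MS} conjectured that $\init(I)$ contains every monomial which precedes a minimal generator of the same degree. We obtain an asymptotic form of this.

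\begin{proposition}
Let $0<\epsilon<1$, $D\ge d$, and $T=\xi_Dm^{1/d}$. If $m/D$ is sufficiently large in terms of $d$ and $\epsilon$, then:
\begin{romannum}
\item the minimal generators of $\init(I)$ of degree at most $D$ involve only variables $x_i$ with $i\le(1+\epsilon)T$;
\item $\init(I)$ contains every monomial of degree $D$ in the variables $x_i$ with $i\le(1-\epsilon)T$.
\end{romannum}
\end{proposition}

\begin{proof}
Let $I_r\subset\C[x_1,\dots,x_r]$ be obtained by setting the later variables to zero. We use two properties of the order \cite[Lemma 2.2]{BS}: the monomials of $\init(I_r)$ are those of $\init(I)$ in $x_1,\dots,x_r$, and $\init(I_r:x_r)=\init(I_r):x_r$. Note also that $D/T\asymp(D/m)^{1/d}$ is as small as we wish.

If $r>(1+\epsilon)T$, then Theorem \ref{thm:main}(i) applies with $N=r$, so $I_r:x_r$ and $I_r$ agree in degrees below $D$. Hence no minimal generator of degree at most $D$ has $x_r$ as its last variable. This proves (i).

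Theorem \ref{thm:main}(ii) applies with $N=\lfloor(1-\epsilon)T\rfloor$. Thus $A(r,m)_D=0$ for every $r\le N$, which proves (ii).
\end{proof}

\smallskip

This includes complete intersections. For $n$ generic quadrics in $n$ variables, and $D\to\infty$ with $D=o(n)$, the two bounds meet at $(1+o(1))\sqrt{8nD}$ variables.

\end{document}
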